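\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\E}{\mathbb E}
\newcommand{\pr}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\aut}{\operatorname{aut}}
\newcommand{\Po}{\operatorname{Po}}
\newcommand{\bs}{\boldsymbol\sigma}
\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}
\newcommand{\cut}[1]{\|#1\|_\square}

\begin{document}
\title{The location of the Ramsey threshold for even cycles and complete bipartite graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For many graphs $H$, the property that every $2$-coloring of the edges of $G(n,p)$ contains a monochromatic copy of $H$ has a sharp threshold $\hat c(n)n^{-1/m_2(H)}$. Whether $\hat c(n)$ converges has been open since the work of Friedgut, R\"odl, Ruci\'nski and Tetali. We prove convergence for a class of graphs that includes all even cycles, complete bipartite graphs and hypercubes that contain a cycle, and we express the limit in terms of random hypergraph $2$-coloring. In fact, the two problems have the same free entropy at every density and every positive temperature.
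\end{abstract}
\maketitle

\section{Introduction and results}

\subsection{Background and motivation}

Call a $2$-coloring of the edges of a graph $G$ \emph{proper} if no copy of a given graph $H$ is monochromatic, and write $G\to H$ if there is no proper coloring. R\"odl and Ruci\'nski \cite{RR93,RR95} proved that if $H$ contains a cycle, then the threshold for $G(n,p)\to H$ has order $n^{-1/m_2(H)}$, where
\[
m_2(H)=\max\Big\{\frac{e(J)-1}{v(J)-2}:J\subset H,\ v(J)\ge3\Big\}.
\]
Friedgut, R\"odl, Ruci\'nski and Tetali \cite{FRRT} showed that the threshold is sharp for the triangle. This has since been extended to many other graphs \cite{SS,FKSS}. These theorems provide a bounded sequence $\hat c(n)$ such that the transition takes place at $(1+o(1))\hat c(n)n^{-1/m_2(H)}$. They do not show that $\hat c(n)$ converges, as it is expected to (see \cite[Section 5.1]{Conlon}). To our knowledge, convergence was not known for any graph $H$ that contains a cycle.

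At the threshold a typical edge lies in a bounded number of copies of $H$. Thus the copies form a sparse $e(H)$-uniform hypergraph on $E(G(n,p))$, and the question is whether this hypergraph is $2$-colorable. Locally it resembles a random hypergraph. Its hyperedges are strongly dependent, however, and colorability is not a local property. We show that for a large class of bipartite graphs the dependencies nevertheless have no effect on the threshold.

\subsection{The main result}

For a hypergraph let $Z_\beta=\sum_\sigma\exp(-\beta E(\sigma))$, where $\sigma$ ranges over the $\pm1$-colorings of the vertices and $E(\sigma)$ counts the monochromatic hyperedges. For the binomial random $k$-uniform hypergraph with $n$ vertices and $\rho n$ expected hyperedges, the \emph{free entropy}
\[
\Phi_k(\rho,\beta)=\lim_{n\to\infty}\frac1n\E\ln Z_\beta
\]
exists \cite{BGT,BCR}. Define
\[
\rho_k=\sup\{\rho:\Phi_k(\rho,\beta)\ge0\text{ for all }\beta>0\}.
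\]
Equivalently, $\rho_k$ is the density up to which the random hypergraph has a $2$-coloring with $o(n)$ monochromatic hyperedges.

A graph $H$ is \emph{strictly $2$-balanced} if only $J=H$ attains the maximum in $m_2(H)$. It is \emph{weakly norming} if the $e(H)$-th root of the homomorphism density of $H$ in $|W|$ is a norm on symmetric kernels $W$. Even cycles, the graphs $K_{s,t}$ with $s,t\ge2$ and the hypercubes of dimension at least two have both properties; for the second see Hatami \cite{Hatami}.

\begin{theorem}\label{Tmain}
Let $H$ be a strictly $2$-balanced, weakly norming graph with $k$ edges that contains a cycle. Let $\aut(H)$ be its number of automorphisms and set
\[
c_H=\big(\aut(H)\rho_k/2\big)^{1/(k-1)}.
\]
Then
\[
\lim_{n\to\infty}\pr\big[G(n,cn^{-1/m_2(H)})\to H\big]=
\begin{cases}0&\text{if }c<c_H,\\1&\text{if }c>c_H.\end{cases}
\]
\end{theorem}

The first moment bound and \cite[Theorem 1.1]{BCR} give
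\[
2^{k-1}\ln2-\ln2-o_k(1)\le\rho_k\le-\ln2/\ln(1-2^{1-k}).
\]
Hence for the cycle of even length $k$,
\[
c_{C_k}=(k\rho_k)^{1/(k-1)}=2(k\ln2)^{1/(k-1)}+O(2^{-k}).
\]
The bound $\rho_4\ge49/12$ of Achlioptas and Moore \cite{AM} yields $2.53<c_{C_4}<2.75$.

Theorem \ref{Tmain} rests on a statement at positive temperature. Let $Z_\beta(G)$ be the partition function of the hypergraph of copies of $H$ in $G$.

\begin{theorem}\label{Tfree}
Let $H$ be as in Theorem \ref{Tmain} and let $\rho,\beta>0$. Choose $p$ so that the expected number of copies of $H$ in $G(n,p)$ is $\rho N$, where $N=\binom n2p$. Then $N^{-1}\ln Z_\beta(G(n,p))\to\Phi_k(\rho,\beta)$ in probability.
\end{theorem}

In particular, for large $k$ the edge colorings of $G(n,p)$ undergo the condensation phase transition established in \cite{BCR}, at the same density and temperature.

\subsection{Discussion and related work}

\subsubsection{Positive temperature and planting}
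We take our positive temperature model from the work of Bapst, Coja-Oghlan and Ra\ss mann \cite{BCR} on hypergraph $2$-coloring. They replace the hard constraints by a finite penalty, so that $\ln Z_\beta$ becomes a Lipschitz function, and they locate a phase transition by comparing the random instance with a planted one. Here the transition is the point at which the free entropy turns negative. What we plant is not a coloring but a small subgraph. We show that at positive temperature a planted copy of $H$ behaves as a dense model of the colorings predicts. This makes the interpolation method of Franz and Leone \cite{FL} and of Bayati, Gamarnik and Tetali \cite{BGT} available, although the constraints are dependent. The cluster size estimates of \cite{BCR} enter only through the consequences listed above.

Theorem \ref{Tfree} yields colorings with $o(N)$ monochromatic copies. To obtain proper colorings we use a finite penalty and a planting argument for a second time. We show that if proper colorings exist with probability $\exp(-o(N))$, then at a slightly smaller density they exist with probability $1-o(1)$.

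\subsubsection{Prior work on sharp thresholds}
For the graphs in Theorem \ref{Tmain}, sharpness is due to Schacht and Schulenburg \cite{SS}. Friedgut, Kuperwasser, Samotij and Schacht \cite{FKSS} treat further graphs and more colors. The corresponding convergence problem for random $k$-SAT was recently solved by Carenini \cite{Carenini}, with another proof in \cite{OpenAI}, and Panchenko \cite{Panchenko} relates that threshold to the zero-temperature M\'ezard--Parisi formula. In $k$-SAT the constraints are independent. Dandi, Gamarnik and Zhu \cite{DGZ} apply spin glass methods to a related minimization problem for monochromatic subgraphs, and Jenssen, Perkins, Potukuchi and Simkin \cite{JPPS} apply the cavity method to subgraph avoidance.

We borrow several further ideas. That a dense set of forced pairs is exposed by a few extra random constraints goes back to Friedgut \cite{Friedgut}, and in the Ramsey setting to \cite{FK,FRRT}. Growing a subgraph by regular and degenerate steps is standard, see \cite{RR93,NS}. The smoothing in \eqref{eW} is the exponential mechanism of \cite{MT}.

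Our proof uses the convexity of the homomorphism density, so convergence for the triangle remains open. We also do not treat more than two colors.

\section{Preliminaries and notation}

Throughout, $H$ is as in Theorem \ref{Tmain} and has $h$ vertices. A \emph{copy} always means a copy of $H$. We write $\mu=1/m_2(H)=(h-2)/(k-1)$ and $N_*=n^{2-\mu}$. Thus $N=\Theta(N_*)$, which exceeds $n$ by a power of $n$.

The graph $H$ is bipartite \cite{Hatami} and has minimum degree at least two. Hence $k\ge4$, and every edge of $H$ is disjoint from some other edge. For a nonnegative symmetric $m\times m$ matrix $W$ let
\[
\hom(W)=m^{-h}\sum_{\phi:V(H)\to[m]}\ \prod_{e\in E(H)}W(\phi e).
\]
As $H$ is weakly norming, $\hom$ is convex. It also satisfies \emph{Sidorenko's inequality}: $\hom(W)$ is at least the $k$-th power of the average entry of $W$ \cite{Hatami}.

The \emph{excess} of a graph $F$ is
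\[
\ex(F)=\mu(e(F)-1)-(v(F)-2).
\]
It is a multiple of $1/(k-1)$. It vanishes for a single edge and for $H$, and it is negative for proper subgraphs of $H$ with at least three vertices. Let $C\not\subset F$ be a copy that shares an edge with $F$. We call $C$ \emph{pendant} if it shares only two vertices with $F$, and \emph{degenerate} otherwise. For a pendant copy, the shared edge is its \emph{root}, the other edges are \emph{children} of the root, and the other vertices are \emph{fresh}.

\begin{fact}\label{Fex}
\begin{enumerate}
\item Adding a pendant copy preserves the excess. Adding a degenerate copy increases it.
\item If $C$ is pendant, then $C$ is the only copy in $F\cup C$ that is not contained in $F$.
\item If $F$ is grown from an edge by adding pendant and degenerate copies and $\ex(F)\le2-\mu$, then $F$ has a proper coloring.
\end{enumerate}
\end{fact}
\begin{proof}
Claim (1) follows from $\ex(F\cup C)=\ex(F)-\ex(F\cap C)$. For (2), a copy $C'\subset F\cup C$ with $C'\not\subset F$ has an edge in $F$. By (1), $\ex(F\cup C')\le\ex(F\cup C)=\ex(F)$. So $C'$ is pendant and has the same $k-1$ new edges as $C$, whence $C'=C$.

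In (3), any subgraph $J$ without isolated vertices can be grown to $F$ by adding copies. Hence $\ex(J)\le2-\mu$, that is, $e(J)\le m_2(H)v(J)$. R\"odl and Ruci\'nski \cite{RR93} proved that if $m_2(H)>1$ and all subgraphs of $F$ satisfy this inequality, then $F\not\to H$; see also \cite{NS}.
\end{proof}

The cut norm of an $n\times n$ matrix is $\cut M=n^{-2}\max_{S,T}|\sum_{S\times T}M|$. Let $\cU$ be the set of symmetric matrices with entries in $\{0,1/n,\dots,1\}$ that are constant on the cells of a partition of $[n]$ into at most $\ln n$ parts. Then $\ln|\cU|=O(n\ln\ln n)$. We need the sparse weak regularity lemma in the following form.

\begin{lemma}[\cite{CFZ,FriezeKannan}]\label{Lreg}
For every $\eps>0$ there is $\eps'>0$ such that the following holds for large $n$. If $0\le A'\le A$ are symmetric matrices and $\cut{A-1}\le\eps'$, then $\cut{A'-U}\le\eps$ for some $U\in\cU$.
\end{lemma}

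\begin{lemma}\label{Lent}
Let $X$ contain each element $z$ of a finite set independently with probability $q_z\le1/2$. Let $w\ge0$ be nonincreasing with $\E w(X)>0$. Then
\[
\E[w(X)]\ln\frac1{\pr[w(X)>0]}\le2\sum_zq_z\,\E\Big[w(X)\Big(1-\frac{w(X+z)}{w(X)}\Big)^2\Big].
\]
\end{lemma}
\begin{proof}
By Jensen's inequality the left side is at most $\operatorname{Ent}(w)=\E[w\ln(w/\E w)]$. Entropy is subadditive over independent coordinates \cite{BLM}. Fix all coordinates but $z$, and let $w_0$ and $yw_0$ be the values of $w$ without and with $z$. The entropy in this coordinate is at most
\[
\E[w\ln(w/w_0)-w+w_0]=q_zw_0(y\ln y-y+1)\le q_zw_0(1-y)^2.
\]
Finally, $\pr[z\notin X]\ge1/2$.
\end{proof}

We use the inequalities of Chernoff, Harris and Janson \cite{JLR} and the Mecke formula for Poisson processes freely.

A \emph{system} is a set of \emph{sites} with a family of \emph{constraints}, which are $k$-tuples of sites. It has a partition function $Z_\beta$ as above. We write $\langle\cdot\rangle$ for the average over independent samples $\sigma^1,\sigma^2,\dots$ from the Boltzmann distribution $\exp(-\beta E(\sigma))/Z_\beta$. Given $r$, let $\bs(v)=(\sigma^1(v),\dots,\sigma^r(v))$. With $b=1-e^{-\beta}$, adding the constraint $(v_1,\dots,v_k)$ changes $\ln Z_\beta$ by
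\begin{equation}\label{eseries}
-\sum_{r\ge1}\frac{b^r}r\sum_{a\in\{\pm1\}^r}\Big\langle\prod_{i=1}^k\one\{\bs(v_i)=a\}\Big\rangle\in[-\beta,0].
\end{equation}

\section{Outline}\label{Sout}

We connect the Ramsey problem with the random hypergraph through a family of systems. Let $p,N$ be as in Theorem \ref{Tfree}. Fix $\nu\in(0,1)$, an integer $m\ge h$ and parameters $s,t,\theta,\omega\in[0,1]$.

Every site has a \emph{position}, which is a pair from $[n]$. The sites come in \emph{particles} of two kinds, all independent.
\begin{itemize}
\item At each pair there are $\Po((1-s)p)$ \emph{singles}. A single consists of one site.
\item There are $\Po(sN')$ \emph{blocks}, where $N'=N/(\nu\binom m2)$. A block consists of a random graph $B=G(m,\nu)$ and a uniformly random injection $\phi:[m]\to[n]$. It has a site at $\phi e$ for each $e\in E(B)$.
\end{itemize}
Thus each pair carries $p$ sites in expectation. Choose $\lambda$ so that $\lambda$ times the expected number of copies in $G(m,\nu)$ equals $\rho\nu\binom m2$. Given the particles, constraints are generated independently as follows.
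\begin{itemize}
\item A \emph{global copy} is a set of $k$ sites from different particles whose positions form a copy. Each global copy is \emph{active}, that is, a constraint, with probability $t$.
\item Each copy in the graph $B$ of a block carries $\Po(\theta\lambda)$ \emph{internal} constraints.
\item Each set of $k$ sites from different particles carries $\Po(\omega\rho k!/N^{k-1})$ \emph{free} constraints.
\end{itemize}
Let $\Psi(s,t,\theta,\omega)=N^{-1}\E\ln Z_\beta$ and $\Phi=\Phi_k(\rho,\beta)$. Coupling Poisson and Bernoulli variables gives
\begin{equation}\label{eends}
\Psi(0,1,0,0)=N^{-1}\E\ln Z_\beta(G(n,p))+o(1),\qquad\Psi(0,0,0,1)=\Phi+o(1).
\end{equation}

Sections \ref{Splant} and \ref{Sfree} prove the next four propositions. The first gives the upper bound.

\begin{proposition}\label{Pupper}
We have $\Psi(0,1,0,0)\le\Phi+o(1)$.
\end{proposition}

For the lower bound we group the sites into blocks, separate the blocks, and compare one block with the random hypergraph.

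\begin{proposition}\label{Pgroup}
For fixed $\nu,m$ we have $\Psi(0,1,0,0)=\Psi(1,1,0,0)+o(1)$.
\end{proposition}

\begin{proposition}\label{Psep}
For fixed $\nu$ we have $\liminf_m\liminf_n\,[\Psi(1,1,0,0)-\Psi(1,0,1,0)]\ge0$.
\end{proposition}

The quantity $\Psi(1,0,1,0)$ describes independent blocks and does not depend on $n$.

\begin{proposition}\label{Pblock}
We have $\liminf_{\nu\to0}\liminf_m\Psi(1,0,1,0)\ge\Phi$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{Tfree}]
The four propositions and \eqref{eends} give convergence in expectation. Adding an edge that lies in $D$ copies changes $\ln Z_\beta$ by at most $\ln2+\beta D$, and $\E D^2=O(1)$ by strict $2$-balancedness. So the Efron--Stein inequality bounds the variance by $O(N)$.
\end{proof}

Let $Q(p)$ be the probability that $G(n,p)$ has a proper coloring. In Section \ref{Sproper} we prove the following.

\begin{proposition}\label{Pamp}
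Let $0<c_0<c_1$ and $\alpha=1/(5k)$. There are $\tau,x_0>0$ such that for large $n$, all $p\in[c_0n^{-\mu},c_1n^{-\mu}]$ and all $x\in[1/N_*,x_0]$,
\[
Q(p)\ge\exp(-xN_*)\quad\Longrightarrow\quad Q\big((1-x^\tau)p\big)\ge\exp(-x^{1+\alpha}N_*).
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{Tmain}]
The value of $p$ in Theorem \ref{Tfree} is $(c+o(1))n^{-\mu}$, where $\rho=2c^{k-1}/\aut(H)$. Let $E_{\min}$ be the least number of monochromatic copies in a coloring of $G$. Then
\[
-\beta E_{\min}\le\ln Z_\beta(G)\le e(G)\ln2-\beta E_{\min}.
\]
If $\rho>\rho_k$, then $\Phi_k(\rho,\beta)<0$ for some $\beta$. By Theorem \ref{Tfree}, $E_{\min}=\Omega(N)$ with probability $1-o(1)$. By monotonicity this settles the case $c>c_H$.

If $\rho<\rho_k$, then $\Phi_k(\rho,\beta)\ge0$ for all $\beta$, so $E_{\min}/N\to0$ in probability. Let $c<c'<c''<c_H$. With probability $1-o(1)$ the graph $G(n,c''n^{-\mu})$ becomes properly colorable after deleting $o(N_*)$ edges. Keeping each edge with probability $c'/c''$ removes all of these with probability $\exp(-o(N_*))$. Hence $Q(c'n^{-\mu})\ge\exp(-o(N_*))$.

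Choose a constant $x_1\le x_0$ so small that the sequence $x_{i+1}=x_i^{1+\alpha}$ satisfies $\sum_ix_i^\tau<(1-c/c')/2$. Apply Proposition \ref{Pamp} with $x_1,x_2,\dots$ as long as $x_i\ge1/N_*$, and then once with $x=1/N_*$. The density stays above $cn^{-\mu}$, and we obtain $Q(cn^{-\mu})\ge\exp(-N_*^{-\alpha})=1-o(1)$.
\end{proof}

\section{The planted copy}\label{Splant}

\emph{In this section all parameters other than $n$ are fixed, and $X$ is the random system of Section \ref{Sout}.}

We first control the effect of adding a few particles.

\begin{lemma}\label{Ladd}
Add a bounded number of particles at prescribed positions to $X$ and generate their constraints. The number of new constraints has second moment $O(1)$. Apart from global copies consisting of new sites only, the expected number of constraints that meet two new particles is $o(1)$.
\end{lemma}
\begin{proof}
The expected number of $j$-tuples of old sites from different particles at given positions is $p^j$. So the global copies whose new sites form a given graph $J$ number $O(n^{h-v(J)}p^{k-e(J)})=O(n^{\ex(J)})$ in expectation. This is $O(1)$, and it is $o(1)$ if $2\le e(J)<k$. Free constraints with $j$ new sites number $O(N^{1-j})$ in expectation, and internal ones $O(1)$. For the second moment, use the Mecke formula to treat the old particles of one constraint as new, and apply the first moment bound again.
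\end{proof}

A \emph{rooted particle} $P$ at a pair $e$ is a single with probability $1-s$. Otherwise it is a block conditioned to have a site at $e$. Its \emph{root} $o$ is the site at $e$. The Mecke formula reads
\begin{equation}\label{emecke}
\E f(X+P,o)=p^{-1}\,\E\sum_{v\in X\text{ at }e}f(X,v).
\end{equation}

Let $A$ be the symmetric matrix that counts the sites at each pair. The sum of $A$ over a set $S\times T$ is a compound Poisson variable with bounded jumps. Since $N/n\to\infty$, a Chernoff bound and a union bound over $S,T$ give
\begin{equation}\label{equasi}
\E\cut{A/p-1}=o(1).
\end{equation}
If $s<1$, the same holds for the singles alone, with $(1-s)p$ in place of $p$.

Fix $r$ and $a\in\{\pm1\}^r$, and let $A_a$ count the sites $v$ with $\bs(v)=a$. We need a dense model of $A_a$ that is insensitive to small changes. With $\Lambda=\sqrt{nN}$ define
\begin{equation}\label{eW}
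W_a=\frac{\sum_{U\in\cU}U\exp(-\Lambda\cut{A_a/p-U})}{\sum_{U\in\cU}\exp(-\Lambda\cut{A_a/p-U})}.
\end{equation}
Under these weights the average of $\cut{A_a/p-U}$ exceeds its minimum by at most $\Lambda^{-1}\ln|\cU|=o(1)$. Therefore Lemma \ref{Lreg} and \eqref{equasi} yield
\begin{equation}\label{edense}
\E\max_{\bs}\cut{A_a/p-W_a}=o(1).
\end{equation}
Adding boundedly many sites changes each entry of $W_a$ by $O(\Lambda/N)=o(1)$.

We use the cut norm in the following way. Let $F$ be a fixed graph with an edge $e_0$, and let $\phi:V(F)\to[n]$ be a uniformly random injection. Let $M$ be a matrix with bounded diagonal and let $g_e$ be bounded nonnegative functions. Then
\begin{equation}\label{ecut}
\E_\phi\Big[M(\phi e_0)\prod_{e\ne e_0}g_e(\phi e)\Big]=O(\cut M+1/n).
\end{equation}
Indeed, once $\phi$ is fixed outside $e_0$, the product is a function of one endpoint of $\phi e_0$ times a function of the other.

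Now let $e_1,\dots,e_k$ be the edges of $H$ and let $\phi:V(H)\to[n]$ be a uniformly random injection. Let $P_i$ be independent rooted particles at $\phi e_i$ with roots $o_i$. Let $X_j=X+P_1+\dots+P_j$, where in $X_k$ the global copy $\{o_1,\dots,o_k\}$ is declared inactive.

\begin{lemma}\label{Lcount}
We have
$\E\big\langle\prod_{i=1}^k\one\{\bs(o_i)=a\}\big\rangle_{X_k}=\E\langle\hom(W_a)\rangle_X+o(1)$.
\end{lemma}
\begin{proof}
Set
\[
T_j=\E\Big\langle\prod_{i\le j}\one\{\bs(o_i)=a\}\prod_{i>j}W_a(\phi e_i)\Big\rangle_{X_j}.
\]
It suffices to show that $T_j=T_{j-1}+o(1)$ for each $j$.

Let $Y$ be a system, and attach each $P_i$ with $i<j$ to $Y$ separately. For a coloring $\sigma$ of $Y$ let $w_i(\sigma,\pm1)$ be the sum, over the colorings of $P_i$ that give the root the color $\pm1$, of the Boltzmann weight of the new constraints. Let $z_i=w_i(\cdot,1)+w_i(\cdot,-1)$ and
\[
K(Y,\phi,\bs)=\E\bigg[\frac{\prod_{i<j}\prod_{l\le r}w_i(\sigma^l,a_l)}{\langle\prod_{i<j}z_i\rangle_Y^r}\bigg]\prod_{i>j}W_a(\phi e_i).
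\]
Here the expectation is over the attached particles and their constraints, and $W_a$ is computed in $Y$.

With probability $1-o(1)$, no constraint of $X_j$ meets two of the $P_i$. This follows from Lemma \ref{Ladd}, except for global copies of new sites only. For those, note that with probability $1-o(1)$ no vertex of $P_i$ outside $\phi e_i$ is used by another $P_{i'}$. As $H$ has minimum degree two or more, the roots then form the only such copy, and it is inactive. By the stability of $W_a$ we conclude that
\begin{align*}
T_{j-1}&=\E\big\langle W_a(\phi e_j)K(X,\phi,\bs)\big\rangle_X+o(1),\\
T_j&=\E\big\langle\one\{\bs(o_j)=a\}K(X+P_j,\phi,\bs)\big\rangle_{X+P_j}+o(1)\\
&=\E\big\langle p^{-1}A_a(\phi e_j)K(X,\phi,\bs)\big\rangle_X+o(1),
\end{align*}
where the last step is \eqref{emecke}.

Insert into the expectation that defines $K$ the indicators that each $P_i$, $i<j$, brings at most $L$ constraints. By Lemma \ref{Ladd} this changes the first two lines, and hence the third, by $O(1/L)$. Now the numerator is bounded and $\langle\prod z_i\rangle$ lies in a fixed compact subinterval of $(0,\infty)$. On this interval we approximate $y\mapsto y^{-r}$ uniformly by a polynomial. Since $\E A(\phi e_j)/p=1$, the resulting error is arbitrarily small.

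A power $\langle\prod z_i\rangle^q$ is the average of $\prod_i\prod_{l\le q}z_i(\sigma^{r+l})$ over $q$ further samples. Fix $X$ and all the samples. The $P_i$ and their constraints are independent, and the law of the $i$-th depends on $\phi$ only through $\phi e_i$. So each monomial has the form $\prod_{i\ne j}g_i(\phi e_i)$ with bounded $g_i\ge0$. By \eqref{edense} and \eqref{ecut}, replacing $A_a/p$ by $W_a$ changes its contribution by $o(1)$.
\end{proof}

The expected number of global copies is $\rho N$. Hence Russo's formula, the Mecke formula, \eqref{eseries} and Lemma \ref{Lcount} give
\begin{equation}\label{edt}
\partial_t\Psi=-\rho\sum_{r\ge1}\frac{b^r}rC_r,\qquad 0\le C_r\le1,\qquad C_r=\sum_{a\in\{\pm1\}^r}\E\langle\hom(W_a)\rangle+o(1).
\end{equation}

\section{The free entropy}\label{Sfree}

\emph{In this section we prove Propositions \ref{Pupper}--\ref{Pblock}. The partial derivatives of $\Psi$ are bounded uniformly in $n$, so it suffices to estimate them at fixed parameter values.}

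\subsection{The upper bound}
\begin{proof}[Proof of Proposition \ref{Pupper}]
Let $s=0$, and let $R_a$ be $1/N$ times the number of sites with $\bs(v)=a$. By \eqref{eseries},
\[
\partial_\omega\Psi=-\rho\sum_{r\ge1}\frac{b^r}r\sum_a\E\langle R_a^k\rangle+o(1).
\]
By \eqref{edense}, $R_a$ is asymptotically the average entry of $W_a$. So \eqref{edt} and Sidorenko's inequality give $\frac d{dt}\Psi(0,t,0,1-t)\le o(1)$. Integrate and use \eqref{eends}.
\end{proof}

\subsection{Forming blocks}
\begin{proof}[Proof of Proposition \ref{Pgroup}]
Let $X$ have parameters $(s,1,0,0)$ with $0<s<1$. Let $z_e(\sigma)$ be the total weight of a new single at $e$, defined like $z_i$ above. For a graph $F$ on $[m]$ and a uniformly random injection $\phi$ put
\[
I(F)=\E\ln\Big\langle\prod_{e\in E(F)}z_{\phi e}\Big\rangle_X,
\]
and write $I_1$ for its value when $F$ has one edge. No constraint contains two sites of one block. Therefore
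\[
\partial_s\Psi=\frac{\E I(G(m,\nu))}{\nu\binom m2}-I_1,
\]
and it suffices to prove $I(F)=I_1+I(F-e_0)+o(1)$ for $e_0\in E(F)$.

Add the site at $\phi e_0$ first, as a single. By Lemma \ref{Ladd}, $I(F)-I_1$ is within $o(1)$ of the expected gain from attaching the sites of $F-e_0$ to the enlarged system. Let $A^{\rm s}$ count the singles. The Mecke formula gives
\[
I(F)-I_1=\E\Big[\frac{A^{\rm s}(\phi e_0)}{(1-s)p}\ln\Big\langle\prod_{e\ne e_0}z_{\phi e}\Big\rangle_X\Big]+o(1).
\]
Without the first factor, the expectation is $I(F-e_0)$. In both expectations restrict each new site to at most $L$ constraints. By the second moment bound of Lemma \ref{Ladd} this costs $O(1/L)$. Then approximate the logarithm by a polynomial, as in the proof of Lemma \ref{Lcount}. In each monomial, \eqref{ecut} and \eqref{equasi} for the singles allow us to replace the first factor by $1$.
\end{proof}

\subsection{Separating the blocks}
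\begin{proof}[Proof of Proposition \ref{Psep}]
Let $s=1$ and $\omega=0$. For a block let $B_a$ be the adjacency matrix of the edges of $B$ whose sites satisfy $\bs(v)=a$. By \eqref{eseries} and the choice of $\lambda$,
\[
\partial_\theta\Psi=-\rho\sum_{r\ge1}\frac{b^r}rC'_r,\qquad C_r'\ge0,\qquad
C'_r=\sum_a\E\Big\langle\frac1{N'}\sum_{\rm blocks}\hom(B_a/\nu)\Big\rangle+O(1/m).
\]
In this proof the implied constants depend on $r$ and $\nu$. We claim that
\begin{equation}\label{eclaim}
C_r'\ge C_r-O(m^{-1/2})-o(1).
\end{equation}
Since $C'_r\ge0$ and $C_r\le1$, the proposition then follows by integrating $\frac d{dt}\Psi(1,t,1-t,0)$.

For an $m\times m$ matrix $V$ with entries in $[0,1]$, let
\[
P_V(i,j)=\sum_{uv\in E(H)}\E\Big[\prod_{e\ne uv}V(\psi e)\,\Big|\,\psi u=i,\ \psi v=j\Big],
\]
where $\psi:V(H)\to[m]$ is uniformly random and each edge has a fixed orientation. Convexity gives the tangent inequality
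\begin{equation}\label{etangent}
\hom(V')\ge m^{-2}\sum_{i,j}P_V(i,j)V'(i,j)-(k-1)\hom(V).
\end{equation}
For $U\in\cU$ and an injection $\phi:[m]\to[n]$, let $U^\phi(i,j)=U(\phi i,\phi j)$ and
\[
\xi_U(\phi)=|\hom(U^\phi)-\hom(U)|+m^{-2}\sum_{i\ne j}|P_{U^\phi}(i,j)-P_U(\phi i,\phi j)|.
\]
This quantity is bounded. A variance computation gives $\E\xi_U(\phi)=O(m^{-1/2})+o(1)$, uniformly in $U$. Since $\ln|\cU|=o(N')$, Chernoff and union bounds show that
\[
\E\max_{U\in\cU}\frac1{N'}\sum_{\rm blocks}\xi_U(\phi)=O(m^{-1/2})+o(1).
\]

Now let $U\in\cU$ be closest to $A_a/p$ in cut norm. Apply \eqref{etangent} to each block with $V=U^\phi$ and $V'=B_a/\nu$. Up to errors of mean $O(m^{-1/2})+o(1)$ we obtain
\[
\frac1{N'}\sum_{\rm blocks}\hom(B_a/\nu)\ge n^{-2}\sum_{u,v}P_U(u,v)\frac{A_a(u,v)}p-(k-1)\hom(U).
\]
The kernel $P_U$ is an average of products of a bounded function of $u$ and a bounded function of $v$. So we may replace $A_a/p$ by $U$, and the right side becomes $\hom(U)$. Finally, $\hom$ is Lipschitz in the cut norm on matrices with entries in $[0,1]$. Thus $\hom(U)-\hom(W_a)$ tends to zero in mean, and \eqref{edt} gives \eqref{eclaim}.
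\end{proof}

\subsection{A single block}
\begin{proof}[Proof of Proposition \ref{Pblock}]
Consider systems with $n_e$ sites at each pair $e$ of $[m]$, in which any $k$ sites whose positions form a copy carry $\Po(\lambda)$ constraints. A block is the case of independent Bernoulli variables $n_e$ with mean $\nu$. Replacing these by $\Po(\nu)$ variables changes $\E\ln Z_\beta$ by $O(\nu^2m^2)$. After division by $\nu\binom m2$ this is negligible as $\nu\to0$.

\emph{Step 1: piling up the sites.} Fix a large $M$, and let $\Gamma=G(m,\nu/M)$ and $S=M\one_\Gamma-\nu$. Given $\Gamma$, let the $n_e$ be independent with law $\Po(\nu+yS(e))$, where $y\in[0,1]$. Then
\[
\frac d{dy}\E\ln Z_\beta=\E\sum_eS(e)I(e),
\]
where $I(e)$ is the expected gain from a new site at $e$, given the system. We show that this derivative is $o(m^2)$.

The constraints of the new site form a Poisson process on the $(k-1)$-sets of sites that complete $e$ to a copy. Its total intensity $u(e)$ is independent of $S(e)$. It has mean $k\rho$, variance $O(1/m)$ and bounded moments. We have
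\[
I(e)=e^{-u(e)}\sum_{j\ge0}\frac{\lambda^j}{j!}\sum_{T_1,\dots,T_j}\ln\langle z_{T_1,\dots,T_j}\rangle,
\]
where the $T_i$ range over these $(k-1)$-sets and $z$ is the total weight of the new site. At the cost of an arbitrarily small error in mean, restrict to $j\le L$, replace $e^{-u(e)}$ by $e^{-k\rho}$, and replace the logarithm by a polynomial.

The result is a linear combination of Boltzmann averages of terms $Y(e)^j$. Here $Y(e)=\lambda\sum_Tf(T)$, and $f\in[0,1]$ depends only on the colors of $T$ in boundedly many samples. With probability $1-m^{-\omega(1)}$ we have $\max_en_e\le\ln m$ and $\cut S=O(m^{-1/2})$. Split $Y(uv)$ according to the colors and the other $h-2$ vertices of the copy. Since $\lambda=O(m^{2-h})$, this writes $Y(uv)^j$ as an average of products of a function of $u$ and a function of $v$, each bounded by a power of $\ln m$. Hence $\sum_eS(e)Y(e)^j=o(m^2)$, as required.

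\emph{Step 2: separating the piles.} We may now take $y=1$. Let $d(e)$ be the number of copies in $\Gamma$ through $e$. Consider the system in which, for each $e\in\Gamma$, every ordered $k$-tuple of sites at $e$ carries $\Po(\lambda d(e)/k)$ constraints, with repeated sites allowed and no other constraints. Interpolate the intensities linearly from this system to the one of Step 1. Let $n_{e,a}$ count the sites at $e$ with $\bs(v)=a$. By \eqref{eseries} the derivative of $\E\ln Z_\beta$ is
\[
\lambda\sum_{r\ge1}\frac{b^r}r\sum_a\E\Big\langle\sum_{\text{copies }C\subset\Gamma}\Big(\frac1k\sum_{e\in C}n_{e,a}^k-\prod_{e\in C}n_{e,a}\Big)\Big\rangle.
\]
This is nonnegative by the inequality of arithmetic and geometric means.

The separated system has $(\nu/M)\binom m2$ piles in expectation, and $\lambda d(e)/k\to\rho M^{1-k}$ in mean as $m\to\infty$. In this limit each pile is a random hypergraph with $n_e=\Po(M)$ vertices and $\Po(\rho M(n_e/M)^k)$ independent hyperedges. By \eqref{eseries}, its expected value of $\ln Z_\beta$ is $M\Phi+o(M)$ as $M\to\infty$. This proves the proposition.
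\end{proof}

\section{Proper colorings}\label{Sproper}

\emph{In this section we prove Proposition \ref{Pamp}. We assume that $p,x$ are as stated there and that $Q(p)\ge\exp(-xN_*)$.}

We choose the constants in the following order. Lemma \ref{Lweight} provides $D$ and Lemma \ref{Lmargin} provides $\gamma$; both depend only on $H$ and $c_1$. Set
\[
\tau=\min\{\gamma/(20k),1/(200k)\},\qquad A=\lceil8/\tau\rceil.
\]
Choose $d$ with $(k-1)^d>A+2kh$ and set $R=2k(d+1)$. Finally, let $x_0$ be sufficiently small. Implied constants do not depend on $x$ or $x_0$. We write
\[
\delta=x^\tau,\qquad\kappa=x^{3/4},\qquad q=\delta^{5k}n^{-\mu},\qquad M=\delta^{5k}N_*,\qquad K=\ln^2n.
\]

\subsection{Demands}
Let $G=G(n,(1-\delta)p)$. A \emph{stub} of a pair $g$ is a set of $k-1$ edges of $G$ that forms a copy together with $g$. A \emph{demand} is a pair $g$ together with a color $a$. A coloring of $G$ \emph{meets} this demand if no stub of $g$ is entirely colored $a$.

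Let $X$ consist of the edges of $G$ and a random set of demands, each present independently with probability $q$. We call edges and demands \emph{items}. Let $\cost(X)$ be the least number of demands of $X$ that a proper coloring of $G$ fails to meet. If there is no proper coloring, the cost is infinite. Set
\[
w(X)=\exp(-\kappa\cost(X)).
\]
Then $w$ is nonincreasing and $\pr[w>0]=Q((1-\delta)p)$. We are going to apply Lemma \ref{Lent} to $w$. The first step is to show that under this weight almost all demands can be met.

\begin{lemma}\label{Lmost}
We have $\E[w\one\{\cost>30\delta M\}]\le N_*^{-2}\,\E w$.
\end{lemma}
\begin{proof}
Let $G'=G(n,\delta p)$ be independent of $G$. Fix $G$. For a set $\mathcal S$ of proper colorings of $G$, let $f(\mathcal S)$ be the probability that some member of $\mathcal S$ extends to a proper coloring of $G\cup G'$. Let $\mathcal S_{g,a}$ consist of the members that meet $(g,a)$. Call $(g,a)$ \emph{expensive} if $f(\mathcal S_{g,a})<\delta^{4k}f(\mathcal S)$.

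We claim that if $f(\mathcal S)\ge\exp(-\delta^{4k+1}N_*)$, then at most a $\delta$-fraction of all demands are expensive. Otherwise, for some $a$ the set $T$ of pairs $g$ with $(g,a)$ expensive has density at least $\delta$. Condition on the event that some $\sigma\in\mathcal S$ extends, and pick one. By Harris' inequality, a given $g\in T$ is an edge of $G'$ at which $\sigma$ meets $(g,a)$ with conditional probability at most $\delta p\cdot\delta^{4k}$. All other edges of $G'\cap T$ get the color $-a$ in the extension, so they contain no copy. Hence with probability at least $f(\mathcal S)/2$, the graph $G'\cap T$ can be made $H$-free by deleting $O(\delta^{4k+1}N_*)$ edges. Keeping each edge with probability $1/2$, we find
\[
\pr[G(n,\delta p/2)\cap T\text{ is $H$-free}]\ge\exp(-O(\delta^{4k+1}N_*)).
\]
By Sidorenko's inequality this graph contains $\Omega(\delta^{2k}N_*)$ copies in expectation. The expected number of pairs of copies that share an edge is $O(N_*)$. So Janson's inequality bounds the same probability by $\exp(-\Omega(\delta^{4k}N_*))$. This contradiction proves the claim.

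By assumption, with probability at least $\frac12e^{-xN_*}$ the set $\mathcal S$ of all proper colorings of $G$ satisfies $f(\mathcal S)\ge\frac12e^{-xN_*}$. For such $G$, reveal the demands of $X$ in random order. Discard a demand if it is expensive, and otherwise replace $\mathcal S$ by $\mathcal S_{g,a}$. During the first $2M$ steps,
\[
f(\mathcal S)\ge\tfrac12e^{-xN_*}\delta^{8kM}\ge\exp(-\delta^{4k+1}N_*).
\]
So each of these steps discards a demand with probability at most $2\delta$. With probability $1-o(1)$ there are at most $2M$ demands. By Markov's inequality, $\pr[\cost\le20\delta M]\ge\frac14e^{-xN_*}$. Therefore
\[
\frac{\E[w\one\{\cost>30\delta M\}]}{\E w}\le4\exp(xN_*-10\kappa\delta M).
\]
The lemma follows because $\kappa\delta M\ge x^{4/5}N_*\ge\max\{xN_*,N_*^{1/5}\}$.
\end{proof}

\subsection{The local structure}
Let $e$ be a uniformly random pair, and let $\Delta=\cost(X+e)-\cost(X)$ be the effect of adding $e$ as an edge. To bound $\Delta$ we explore the graph $\Gamma$ that consists of $e$ and all pairs carrying an item.

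To \emph{process} an edge means to go through the copies in $\Gamma$ that contain it, in lexicographic order, and to add each one that is not yet contained in the explored graph. Let $E_0=\{e\}$. Obtain $E_{i+1}$ by processing the unprocessed edges of $E_i$ in a fixed order.

For $1\le j<R$, the exploration $\cE_j$ continues from $E_{j+1}$ as follows. The edges of $E_j\setminus E_{j-1}$ are called \emph{gates}, and they are the \emph{stems} of generation $0$. Whenever processing a stem adds a pendant copy, we select one edge of this copy that is disjoint from the stem and assign it to the next generation. The selected edge is a \emph{leaf} if its generation is at least $3k$ and at most $D$ copies were added at its parent stem. Otherwise it is a stem. All stems and leaves get processed, but nothing is selected below a leaf.

We abort, at any stage, as soon as the explored graph has more than $K$ edges. Let $\mathcal F$ be the set of all possible outcomes for a given $e$, over all graphs $\Gamma$, all selections and all $j<R$.

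\begin{lemma}\label{Lweight}
There is $D$, independent of $R$, such that
\[
\sum_{F\in\mathcal F}(1000p)^{e(F)-1}n^{(1-1/(6k))\ex(F)}=O(1).
\]
\end{lemma}
\begin{proof}
The summand is a product of one factor for each added copy. Consider the processing of one edge. The factors of all possible pendant copies, with their selections, sum to $O(n^{h-2}p^{k-1})=O(1)$. Those of all possible degenerate copies, with their places in the list, sum to $O(K^{h+1}n^{-1/(6k(k-1))})\le1/(K+k)$ by Fact \ref{Fex}. The pendant copies appear in lexicographic order, and there are at most $K+k$ degenerate ones. So the lists of $i$ copies have total weight at most $C^i/i!$, where $C$ depends only on $H$ and $c_1$.

Thus everything below a leaf has total weight at most $e^C$. Let $u=\exp(Ce^C)+1$ and choose $D$ with $\sum_{i>D}(Cu)^i/i!\le1$. By induction on the height, everything below a stem of generation at least $3k-1$ has total weight at most $u$. Each of the at most $R+3k$ earlier levels replaces a bound $y$ by at most $\exp(Cy^k)$.
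\end{proof}

Call $(X,e)$ \emph{tame} if no exploration $\cE_j$ aborts and all have excess at most $2-\mu$. Let $L$ be the largest number of edges in these explorations. Harris' inequality gives $\E[w\one\{F\subset\Gamma\}]\le(3p)^{e(F)-1}\E w$. An excess above $2-\mu$ is at least $2-\mu+1/(k-1)$. So Lemma \ref{Lweight} yields
\begin{equation}\label{etame}
\E[wL^2]=O(\E w),\qquad\E[w\one\{\text{not tame}\}]=O\big(N_*^{-1-1/(4k)}\big)\E w.
\end{equation}

\subsection{Recoloring}\label{Srecolor}
Assume that $(X,e)$ is tame and $\cost(X)\le30\delta M$. The excess increases fewer than $2k$ times along $E_0,\dots,E_R$. So there are $i$ and $j=i+d<R$ with $\ex(E_i)=\ex(E_{j+1})$. Then $E_{j+1}$ arises from $E_i$ by adding pendant copies only.

We work with $\cE_j$. The \emph{region} of a gate is the union of the pendant copies that descend from it. Their fresh vertices are \emph{internal} to the region. A gate is \emph{dirty} if an internal vertex of its region lies on one of the added degenerate copies, and \emph{clean} otherwise. There are at most $2kh$ dirty gates. A clean region meets the rest of the explored graph only in its gate. By Fact \ref{Fex}(2), every copy of $\Gamma$ through a non-gate stem or a leaf of a clean region is one of the pendant copies of that region.

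Let $F$ consist of $E_j$ and the copies added at the stems of clean regions. From now on, a region means its part in $F$. The edges of $E_j$ and the stems and leaves of $F$ are called \emph{cleared}.

We give each cleared edge a \emph{target} color. On $E_i$ we use a proper coloring, which exists by Fact \ref{Fex}(3). Every other cleared edge gets the color opposite to that of its parent. Obtain $Y$ from $X$ by removing all items on cleared pairs and adding, at each leaf of $F$, the demand for its target color. We identify a leaf with this demand.

For any set $Y'$ of items with $\cost(Y')\le40\delta M$, let $\mathcal V(Y')$ be the set of demands missed by the lexicographically first optimal coloring. If the cost is larger, set $\mathcal V(Y')=\emptyset$. Thus $|\mathcal V(Y')|\le40\delta M$ always.

We now run rounds $t=1,\dots,A$. Initially the dirty gates are \emph{spoilt}. An edge of $E_{l}\setminus E_{l-1}$ with $i\le l<j$ is spoilt if all its children in one of its pendant copies are spoilt (here $E_{-1}=\emptyset$). A cleared edge is \emph{restored} if it or one of its ancestors is spoilt.

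In round $t$, let $Z_t$ be the set of restored edges that belong to $G$. If $\mathcal V(Y\cup Z_t)$ contains a leaf that is not restored, pick one, call it $g_t$, and declare its gate spoilt. Otherwise the procedure \emph{succeeds}. Fewer than $(k-1)^d$ gates are ever spoilt, so no edge of $E_i$ is ever restored.

\begin{lemma}\label{Lsuccess}
If the procedure succeeds, then $\Delta\le3L$.
\end{lemma}
\begin{proof}
Suppose it succeeds in round $t$. The graph of $Y\cup Z_t$ is a subgraph of $G$, so $\cost(Y\cup Z_t)\le\cost(X)+L\le40\delta M$. Take the coloring that defines $\mathcal V(Y\cup Z_t)$. Extend it by the target colors on the set $O$ of cleared edges that are not restored. Let $C$ be a copy in $G+e$ that meets $O$. There are three cases.

If $C\subset E_i$, then $C$ is not monochromatic by the choice of the targets.

Suppose that $C\not\subset E_i$ contains an edge of $O$ other than a leaf. By Fact \ref{Fex}(2), $C$ is one of the pendant copies of $F$. Its root lies in $O$, because no descendant of a restored edge does. One of its children lies in $O$ as well. This is the selected edge if the root is a stem, and an unspoilt child otherwise. These two edges have opposite colors.

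In the remaining case $C$ is a pendant copy at a leaf $g\in O$, and $C-g$ is a stub of $g$ in $Y\cup Z_t$. The demand at $g$ is met, so $C$ is not monochromatic.

Thus we have a proper coloring of $G+e$. A demand of $X$ that it misses either lies in $\mathcal V(Y\cup Z_t)$, or sits on a cleared pair, or has a stub that meets $O$. In the last two cases its pair has been explored. So there are at most $2L$ such demands.
\end{proof}

\subsection{Quiet planting}
It remains to show that $A$ failures in a row are unlikely. Once the cleared edges are gone, the rest of $F$ is sparse enough to be hidden among the random items. As a result, each $g_t$ behaves like a random demand.

For each edge of $F$ that is not cleared, pick one item of $X$ on it. Let $\Pi$ consist of these items and the leaves. We also regard $\Pi$ as a set of edges of $F$.

\begin{lemma}\label{Lmargin}
There is $\gamma=\gamma(k,D)>0$ with the following property. Let $g$ be a leaf and $J\subset\Pi-g$. Let $v_*(J)$ be the number of vertices of $J$ outside $V(E_j)\cup g$. Then $v_*(J)-\mu|J|\ge\gamma|J|$.
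\end{lemma}
\begin{proof}
Both sides are additive over regions. So let $J\ne\emptyset$ lie in one region. Let $V$ consist of the vertices of $J$ and of $g$. For a copy $C$ of the region, let $s(C)$ be the number of its fresh vertices in $V$, minus $\mu$ times the number of its non-root edges in $J$.

If $C$ has no fresh vertex in $V$, then $s(C)=0$. The same holds if $C$ is \emph{full}, meaning that all its non-root edges lie in $J$. In every other case strict $2$-balancedness gives $s(C)\ge1/(k-1)$.

A full copy contains a leaf. Its root therefore carries at most $D$ copies. The endpoints of this root lie in $V$ and are fresh in the preceding copy, which is not full. Hence
\[
S=\sum_Cs(C)\ge\frac{|J|}{(k-1)^2(D+1)}.
\]
If $g$ is in another region, then $v_*(J)-\mu|J|=S$ and we are done. Otherwise $v_*(J)-\mu|J|=S-2$. It suffices to show that $S>2$, because then $S-2\ge1/(k-1)$ and so $S-2\ge S/(2k)$.

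Consider the chain of at least $3k$ copies that leads from the gate to $g$. None of them is full. If each has a fresh vertex in $V$, then $S>3$. Otherwise take one that has none, and let $T$ be the union of the copies below its selected edge. If $J\cap T=\emptyset$, then the copies of $T$ contribute $2$ to $S$, and the others contribute a positive amount by the argument above.

If $J\cap T\neq\emptyset$, regrow $T$ from $g$ by pendant copies, and define $s'$ like $s$ for this order. The copies of $T$ contribute $2+\sum s'(C)$ to $S$. Take a copy closest to $g$ that has a fresh vertex in $V$. If it were full, then both endpoints of its root would lie in $V$, so its root would be $g$. But the only copy of $F$ through $g$ contains a stem, which is not in $\Pi$. Hence this copy has $s'>0$.
\end{proof}

\begin{lemma}\label{Lfail}
Let $\mathcal B$ be the event that $(X,e)$ is tame, $\cost(X)\le30\delta M$, and all $A$ rounds fail. Then $\E[w\one_{\mathcal B}]=O(x^2)\,\E w$.
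\end{lemma}
\begin{proof}
A \emph{pattern} is the isomorphism type of all the data produced on $\mathcal B$. It comprises the rooted graph $F$ with its stems and leaves, the indices $i,j$, the targets, the types of the items in $\Pi$, the cleared edges that lie in $G$, the dirty gates, and $g_1,\dots,g_A$. These data determine $Z_1,\dots,Z_A$. Every placement of $F$ with root $e$ belongs to $\mathcal F$, and it admits $O(48^{e(F)})$ choices of the remaining data.

Fix a pattern and an injection $\phi:V(F)\to[n]$. With probability at most $(3p)^{e(F)-1}$, the set $X$ contains the picked items and has an item on every cleared pair other than the root. Given this event, $Y$ has the law of $X\cup\phi\Pi$ conditioned on $X$ having no item on a cleared pair. The latter condition has probability at least $1/2$. Moreover $w(X)\le2^{e(F)}w(Y)$ in the construction of Section \ref{Srecolor}. As $e$ is uniformly random, Lemma \ref{Lweight} reduces the assertion to the bound
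\begin{equation}\label{egoal}
\E\Big[w(X\cup\phi\Pi)\prod_{t\le A}\one\{\phi g_t\in\mathcal V(X\cup\phi\Pi\cup\phi Z_t)\}\Big]=O(x^2)\,\E w
\end{equation}
for uniformly random $\phi$, uniformly over all patterns.

Let $\Pi_t$ be the part of $\Pi$ in the regions whose gates are restored in round $t$, and let $\Pi_{A+1}=\Pi$. Let $U_t$ consist of $V(E_j)$ and the vertices of these regions. Then $\Pi_t+g_t\subset\Pi_{t+1}$, and $g_t$ is disjoint from $U_t$. Define
\[
f_t(Y')=w(Y')\prod_{l\le t}\one\{\phi g_l\in\mathcal V(Y'\cup\phi Z_l)\},\qquad
\pi_t=\frac{\E f_t(X\cup\phi\Pi_{t+1})}{\E w}.
\]
Then $\pi_0\le1$, and \eqref{egoal} says that $\pi_A=O(x^2)$. The function $f_t$ depends on $\phi$ only through its values on $U_t\cup g_t$.

Condition on these values, and let $\Pi'=\Pi_{t+1}\setminus(\Pi_t+g_t)$. With respect to the law of $X$, the set $X\cup\phi\Pi'$ has the nondecreasing density
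\[
\ell(X)=\E_\phi\frac{\one\{\phi\Pi'\subset X\}}{\pr_X[\phi\Pi'\subset X]}.
\]
To bound $\E\ell^A$, draw $A$ independent extensions of $\phi$ one after another. An extension maps a given $J\subset\Pi'$ into the earlier images with probability at most $O(K/n)^{v_*(J)}$. Each item has probability at least $q\ge n^{-\mu-\gamma/2}$. Since $v_*(J)\le2|J|$, Lemma \ref{Lmargin} gives
\[
\E\ell^A\le\Big(1+\sum_{\emptyset\ne J\subset\Pi'}O(K/n)^{v_*(J)}q^{-|J|}\Big)^A
\le\Big(1+\sum_{l\ge1}O(K^3n^{-\gamma/2})^l\Big)^A\le2.
\]
By Harris' inequality, $\E[w\ell^A]\le2\,\E w$. Let $Y'=X\cup\phi(\Pi_t+g_t)$, so that $f_t(Y')\le w(X)$. H\"older's inequality yields
\[
\pi_t=\frac{\E[\ell(X)f_t(Y')]}{\E w}\le2^{1/A}\Big(\frac{\E f_t(Y')}{\E w}\Big)^{1-1/A}.
\]

Now condition only on the values of $\phi$ on $U_t$. Then $\phi g_t$ is uniform among at least $n^2/3$ demands. Adding a given demand to $X$ is the same as conditioning on its presence, which has probability $q$. Therefore
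\[
\E f_t(Y')\le\frac3{n^2q}\,\E\big[f_{t-1}(X\cup\phi\Pi_t)\,|\mathcal V(X\cup\phi\Pi_t\cup\phi Z_t)|\big]\le120\,\delta\,\pi_{t-1}\,\E w.
\]
So $\pi_t\le2^{1/A}(120\delta\pi_{t-1})^{1-1/A}$. As $\sum_{l=1}^A(1-1/A)^l\ge A/4$, we conclude that $\pi_A\le2(120\delta)^{A/4}=O(x^2)$.
\end{proof}

\subsection{Proof of Proposition \ref{Pamp}}
Apply Lemma \ref{Lent} to $w$. Adding a demand raises the cost by at most one, so the demands contribute $O(\kappa^2N_*)\,\E w$ to the right side. The edges contribute $O(N_*)\,\E[w\min\{1,\kappa\Delta\}^2]$.

By Lemma \ref{Lsuccess} we have $\Delta\le3L$, unless $\cost(X)>30\delta M$, or $(X,e)$ is not tame, or $\mathcal B$ occurs. Hence Lemma \ref{Lmost}, \eqref{etame} and Lemma \ref{Lfail} give
\[
-\ln Q((1-\delta)p)=O(N_*)\big(\kappa^2+N_*^{-2}+N_*^{-1-1/(4k)}+x^2\big)=O\big(x^{1+1/(4k)}N_*\big).
\]
If $x_0$ is small enough, this is at most $x^{1+\alpha}N_*$. \qed

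\end{document}
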